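# Homological mirror symmetry for toric hypersurfaces of general type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a sufficiently ample smooth hypersurface, of dimension $n\ge2$, in an arbitrary smooth projective toric variety, with any ambient Kähler class. We prove that the Fukaya category of the compact manifold $X$ is a category of matrix factorizations on a toric Calabi–Yau $(n+2)$-fold. In high degree the mirror is the one proposed by Gross, Katzarkov and Ruddat. We deduce a gluing formula for the Fukaya category of $X$ whose interior pieces are pairs of pants.

## 1. Introduction

Pascaleff and Sibilla [PS1] identified the Fukaya category of a curve in $(\mathbb C^*)^2$ with matrix factorizations on a toric Calabi–Yau threefold, by gluing pairs of pants. They expected such gluing in all dimensions. In [PS2] they treated closed curves and raised the case of compact manifolds of higher dimension. For compact toric hypersurfaces of general type, Gross, Katzarkov and Ruddat [GKR] had proposed a mirror and checked its Hodge numbers.

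The best previous results I know are these.

- **Noncompact hypersurfaces.** Gammage and Shende [GS], with Zhou [Zh], treat hypersurfaces in $(\mathbb C^*)^{n+1}$.
- **Compact, $c_1\ge0$.** Sheridan [Sh1, Sh2] treats projective hypersurfaces. Ganatra, Hanlon, Hicks, Pomerleano and Sheridan [GHHPS] treat many Calabi–Yau toric hypersurfaces.
- **Compact, general type.** Curves are treated by Seidel [Se1], Efimov [Ef] and [PS2]. In higher dimension, Ueda [U] treats hypersurfaces of sufficiently high degree in projective space.

This paper treats general type hypersurfaces in every smooth projective toric variety.

### Statement

Let $V$ be a smooth projective toric variety of dimension $n+1\ge3$, with ray generators $u$ and toric divisors $D_u$. Let $\mathcal L$ be an ample line bundle with polytope $P$, and let $X\in|\mathcal L|$ be smooth. Let $\omega$ be the restriction to $X$ of a Kähler form of class $\sum\lambda_u[D_u]$, with $\lambda_u>0$. Put
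$$\kappa=\min_C\,(K_V+\mathcal L)\cdot C,$$
where $C$ runs over torus-invariant curves. We assume:

- **(H1)** $2\kappa\ge n$, and $\mathcal L\cdot C\ge4$ for all $C$.
- **(H2)** $(K_{V'}+\mathcal L)\cdot C\ge\dim V'-3$ for every toric subvariety $V'\subseteq V$ of dimension at least $3$ and every $C\subset V'$.
- **(H3)** $P$ has a regular unimodular triangulation $\mathcal T$.

These hold for all sufficiently divisible powers of any ample bundle on any $V$. For (H3) this is the Knudsen–Mumford–Waterman theorem.

Let $Y$ be the smooth toric Calabi–Yau variety whose fan is the cone over $\mathcal T$. Its regular functions have a basis $\chi^\ell$, indexed by integral affine functions $\ell\ge0$ on $P$. Let $\ell_u$ be the lattice distance to the facet with normal $u$, and set
$$w=\chi^1,\qquad t_u=\chi^{\ell_u},\qquad P^\circ=\{\ell_u\ge1\ \text{for all }u\},\qquad \operatorname{ord}\ell=\min_{P^\circ}\ell .$$
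Let $Z\subset Y$ be the union of the compact toric strata. Write $\mathrm{MF}_Z$ for the split-closed category of matrix factorizations supported on $Z$.

Let $\Lambda$ be the Novikov field over $\mathbb C$, with variable $q$. The Fukaya category $\mathcal F(X,\omega)$ is the $\mathbb Z/2$-graded category of tautologically unobstructed branes, specified in §5.

**Theorem A.** *Assume (H1)–(H3). There are $c_u\in\mathbb C^*$ and $b_\ell\in\Lambda$ such that, for*
$$W=w+\sum_u c_uq^{\lambda_u}t_u+\sum_{\kappa<\operatorname{ord}\ell\le n}b_\ell\chi^\ell,$$
*there is a quasi-equivalence of $\mathbb Z/2$-graded $A_\infty$-categories*
$$D^\pi\mathcal F(X,\omega)\simeq \mathrm{MF}_Z(Y_\Lambda,W).$$
*This category is smooth, proper, and split-generated by finitely many Lagrangian spheres.*

If $\kappa\ge n$, the last sum is empty and $W$ is the potential of [GKR].

For hypersurfaces of degree $d$ in $\mathbb P^{n+1}$, the hypotheses read $d\ge5$ for $n=2$, $d\ge7$ for $n=3$, and $d\ge2n$ for $n\ge4$. In particular, every smooth surface of general type in $\mathbb P^3$ is covered. I do not compute the constants $c_u$ and $b_\ell$, and I do not treat lower degrees. The gluing formula is Corollary B in §7.

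### Method

As in [Se1, Sh1, GHHPS], we deform an equivalence for $X^\circ=X\cap(\mathbb C^*)^{n+1}$. There are three new steps.

1. In general type, the deformation involves Hochschild classes of arbitrarily high degree. We filter them using $P^\circ$. The obstruction groups then become the cohomology of $V$ above the middle degree (§3).
2. The mirror of $X^\circ$ is the boundary of a toric stack. We construct Lagrangian spheres mirror to a generating set of line bundles on it (§4). For smooth Fano varieties this is in [GHHPS].
3. We detect the first-order deformation classes using small ovals of a real hypersurface (§5).

## 2. Notation

Let $N$ be the lattice containing the vertices of $P$, and let $M$ be its dual, so that $u\in M$. Since $\kappa\ge1$, $P^\circ$ is a lattice polytope with the same normal fan as $P$, and its edges have length at least $\kappa$. Put the origin at a lattice point of $P^\circ$. Then $\ell_u=u+a_u$ with $a_u\ge1$. For $v\in M$ put
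$$\varphi(v)=-\min_Pv,\qquad\psi(v)=-\min_{P^\circ}v .$$

Call a multi-index $\alpha=(\alpha_u)\ge0$ *conical* if its support spans a cone of the fan of $V$. Each $v$ equals $\sum\alpha_uu$ for a unique conical $\alpha$. Writing $|v|=\sum\alpha_u$, we have
$$\varphi(v)=\sum\alpha_ua_u,\qquad\psi(v)=\varphi(v)-|v|.$$

Likewise, each $\chi^\ell$ is uniquely $w^kt^\alpha$ with $\alpha$ conical, and $\operatorname{ord}\ell=k+|\alpha|$. Thus $\operatorname{ord}$ is the order of vanishing at the torus-fixed point of $\operatorname{Spec}\mathcal O(Y)$. The associated graded ring is
$$\operatorname{gr}\mathcal O(Y)=\mathrm{SR}(V)[w],$$
where $\mathrm{SR}(V)$ is the Stanley–Reisner ring of the fan, in the variables $t_u$.

**Lemma 1.** *In a smooth lattice polytope with all edges of length at least $k$, a vertex not on a facet has lattice distance at least $k$ from that facet.*

*Proof.* The distance decreases along some edge leaving the vertex. It then decreases by at least $k$, and it remains nonnegative. ∎

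A *bidegree* is a pair $(v,\delta)\in M\times\mathbb Z$, consisting of a weight and a cohomological degree. Its *level* is
$$\operatorname{lev}(v,\delta)=\delta-2\psi(v).$$
Level is superadditive, with equality exactly when the two weights lie in a common cone. For $\ell=v+m$, the monomial $\chi^\ell$ has bidegree $(v,2m)$ and level $2\operatorname{ord}\ell$.

For a finite-dimensional bigraded $A_\infty$-category, let $C^\delta_v$ denote its Hochschild cochains of bidegree $(v,\delta)$. The Gerstenhaber bracket has bidegree $(0,-1)$. Cochains of a fixed length occur in only finitely many bidegrees. Hence any sum of cochains with finitely many terms in each bidegree converges.

Call a polynomial ring $R$ *positive* if its variables are bihomogeneous of even degree and their bidegrees lie in an open half-space.

**Lemma 2.** *Let $R$ be positive. Let $\mathcal D$ be a bigraded $R$-linear $A_\infty$-category with finitely many objects, whose morphism complexes are free over $R$ with finitely generated cohomology. Then $\mathcal D$ is homotopy equivalent to a homogeneous $A_\infty$-structure on $B\otimes R$, where $B$ is a finite-dimensional minimal model of $\mathcal D\otimes_R\mathbb C$. The equivalence specializes at every point of $\operatorname{Spec}R$.*

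*Proof.* The ring $R$ has finite global dimension. So each morphism complex has a finite semifree resolution, and acyclic complexes of free modules are contractible. The resolutions are therefore homotopy equivalences. Cancel the constant entries of their differentials and apply homotopy transfer. ∎

## 3. The B-side

### 3.1 A family of categories

Choose a regular triangulation $\mathcal T_0$ of $P$ that is a cone from $0$ over a lattice triangulation of $\partial P$. It defines a smooth proper toric stack $\mathcal S$, with boundary $i:\partial\mathcal S\to\mathcal S$. Put $\mathcal Y=\operatorname{Tot}K_{\mathcal S}$, so that $\mathcal O(\mathcal Y)=\mathcal O(Y)$.

We use three known results, each compatible with torus actions.

- **Knörrer periodicity** [Is]. $\mathrm{Coh}(\partial\mathcal S)$ is equivalent to the category of graded matrix factorizations of $(\mathcal Y,w)$.
- **Variation of GIT** [BFK2]. The spaces $Y$ and $\mathcal Y$ are GIT quotients of one representation with trivial determinant. So their factorization categories are $\mathcal O(Y)$-linearly equivalent, for any family of potentials.
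- **Hochschild–Kostant–Rosenberg (HKR)** [LP, Pr, BFK1]. There is a morphism from $R\Gamma(Y,(\wedge^\bullet T_Y,\iota_{dW}))$ to the Hochschild cochains of the factorization category. It is defined over any ring of parameters and sends a function $g$ to $g\cdot\mathrm{id}$. For the graded category of $(Y,w)$ it is a quasi-isomorphism.

Let $R$ be the polynomial ring in variables $b_u=b_{\ell_u}$ and $b_\ell$, for $\kappa<\operatorname{ord}\ell\le n$. Grade it so that
$$W_b=w+\sum b_ut_u+\sum b_\ell\chi^\ell$$
has bidegree $(0,2)$. For $p$ in the interior of $P^\circ$, the functional $\langle v,p\rangle+\delta/2$ takes the value $1-\ell(p)<0$ on each variable $b_\ell$. So $R$ is positive.

Every monomial of $W_b$ vanishes on the zero section $\mathcal S\subset\mathcal Y$. Thus $W_b=\tau\cdot s_b$, where $\tau$ is the tautological section.

Let $E_1,\dots,E_k$ be line bundles that split-generate $\mathrm{Coh}(\mathcal S)$; they are chosen in §4. Give them equivariant structures, and let $\mathcal K_j$ be the factorization $(\tau,s_b)$ tensored with $E_j$. The cohomology of the Čech complex $\hom(\mathcal K_i,\mathcal K_j)$ is computed on the proper stack $\mathcal S$, so it is finitely generated over $R$.

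Lemma 2 gives an $A_\infty$-structure $\mu^B(b)$ on $B\otimes R$. Here $(B,\mu_0)$ is the minimal model of the full subcategory on the objects $i^*E_j$.

These objects split-generate $\mathrm{Perf}(\partial\mathcal S)$, because $i_*$ is conservative. The Hochschild cohomologies of $\mathrm{Perf}(\partial\mathcal S)$ and $\mathrm{Coh}(\partial\mathcal S)$ agree, since both are the self-Ext of the diagonal of this Gorenstein stack. Hence HKR at $b=0$ computes $HH^*(B)$.

Over $R$, HKR sends $\chi^\ell$ to the class of $\pm\partial\mu^B/\partial b_\ell$. To see this, let $Q$ be the differential of the factorizations. The derivative of the dg structure is $[\partial Q/\partial b_\ell,\,\cdot\,]$. Differentiating $Q^2=W_b$ gives $[Q,\partial Q/\partial b_\ell]=\chi^\ell$. So the two cocycles differ, up to sign, by the coboundary of the length-zero cochain $\partial Q/\partial b_\ell$.

### 3.2 A Koszul model

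We use a version of Borisov's double Koszul complex [Bor]. Let $\widetilde M$ be the space of complex affine functions on $N$. Logarithmic forms on $Y$ are $\mathcal O_Y\otimes\wedge^\bullet\widetilde M$, and $d\chi^\ell=\chi^\ell\otimes\ell$. Let $\mathrm{vol}$ generate $\wedge^{n+2}\widetilde M$. Contraction with the volume form $w\,\mathrm{vol}$ identifies $(\wedge^\bullet T_Y,\iota_{dW})$ with $(\Omega_Y^\bullet,dW\wedge)$.

Let $\mathrm{SR}(\mathcal T)$ be the Stanley–Reisner ring of $\mathcal T$, with a variable $y_x$ for each vertex $x$. For a nonzero monomial $y$ in it, let $Y_y\subset Y$ be the toric subvariety given by its support. In particular $Y_1=Y$. Define
$$\mathbb K_W=\bigoplus_y\ y\,\Gamma(Y_y,\mathcal O)\otimes\wedge^\bullet\widetilde M,\qquad d=\sum_xy_x\iota_x+dW\wedge,$$
where $\iota_x$ is contraction with evaluation at $x$. The space $\Gamma(Y_y,\mathcal O)$ is spanned by those $\chi^\ell\in\mathcal O(Y)$ for which $\ell$ vanishes on the support of $y$.

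This complex computes $R\Gamma(Y,(\Omega^\bullet,dW\wedge))$. Indeed, on a toric chart, its sheaf version with $W=0$ is a tensor product of the complexes
$$\big(\mathbb C[z,y]/(zy)\otimes\wedge^\bullet(d\log z),\ y\iota\big).$$
Each of these has cohomology $\mathbb C[z]\oplus\mathbb C[z]\,dz$. So the sheaf version resolves $\Omega^\bullet$, and $dW\wedge$ makes it a first-quadrant double complex. Finally, $H^{>0}(Y_y,\mathcal O)=0$ because the fan of $Y_y$ has convex support.

For $\ell=v+m$ and $\eta\in\wedge^p\widetilde M$, the element $y\chi^\ell\eta$ has
$$\text{bidegree }(v,\,2m+n-p)\quad\text{and}\quad\text{level }2\operatorname{ord}\ell+n-p.$$
A function $g$ corresponds to $gw\,\mathrm{vol}$.

For a face $\Pi$ of $P$, let $\Pi^\perp\subset\widetilde M$ be the space of functions vanishing on $\Pi$. The ring $\mathrm{SR}(\mathcal T|_\Pi)$ is Cohen–Macaulay, by Reisner's theorem. As $\ell$ runs over a basis of $\widetilde M/\Pi^\perp$, the elements $\sum_x\ell(x)y_x$ form a regular sequence in it. Call the quotient $A(\Pi)$.

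**Proposition 3.**

1. *$HH^\delta_v(B)=0$ for $\delta<2\varphi(v)$.*
2. *$HH^{2a_u}_u(B)$ is one-dimensional, spanned by $t_u$.*
3. *$HH^1(B)$ consists of the classes of the weight derivations, parametrized by $N_{\mathbb C}$.*

*Proof.* Let $\Pi$ be the face on which $v$ is minimal. The weight $v$ part of $\mathbb K_w$ is
$$\chi^{v+\varphi(v)}\big(\mathrm{SR}(\mathcal T|_\Pi)\oplus w\,\mathbb C[w]\big)\otimes\wedge^\bullet\widetilde M .$$
The second summand is a subcomplex. Its cohomology is $w\cdot1\wedge(\wedge^jM_{\mathbb C})$, in degree $2\varphi(v)+n+1-j$. The quotient complex has cohomology $A(\Pi)\otimes\wedge^j\Pi^\perp$, in degree $2\varphi(v)+n-j$.

The only class below degree $2\varphi(v)$ occurs when $\Pi$ is a vertex and $j=n+1$. The connecting map $\eta\mapsto w\cdot1\wedge\eta$ is injective on it. This proves (1).

If $\Pi$ is a facet, the quotient contributes only in degrees at least $2\varphi(v)+n-1$. This proves (2).

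If $v=0$, the quotient contributes only in degree $n\ge2$. If $v\ne0$, then $\varphi(v)\ge1$. Hence $\dim HH^1(B)=n+1$. The weight derivations act faithfully on the nonzero classes $t_u$, so they span $HH^1(B)$. ∎

### 3.3 The obstruction groups

Now give the variables $b$ values in $\Lambda$, with all $b_u\ne0$. By superadditivity, every component of $\mu^B(b)$ has level at least $2$, and each factor $b_\ell$ raises this bound by $2\operatorname{ord}\ell-2$.

Let
$$G^f=\prod_vC_v^{\,f+2\psi(v)}$$
be the space of cochains of level $f$, with coefficients in $\Lambda$. Let $d_0:G^f\to G^{f+1}$ be the leading part of $[\mu^B(b),\,\cdot\,]$. It depends only on the $b_u$.

**Proposition 4.** *$H^f(G)=0$ for $f>2n$. For even $f$ with $2\kappa<f\le2n$, the group $H^f(G)$ is spanned by the level $f$ parts of the cochains $\partial\mu^B/\partial b_\ell$ with $\operatorname{ord}\ell=f/2$.*

*Proof.* Since $\mathbb K_{W_b}$ is free over $R$, HKR is represented by a homogeneous $R$-linear chain map. After specializing $b$, its level-preserving part is a chain map $\operatorname{gr}\mathbb K_W\to G$.

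Filter both sides by $|v|$. These filtrations are complete and bounded below. On associated graded complexes we get the map at $b=0$, which is a quasi-isomorphism. So $H^*(G)=H^*(\operatorname{gr}\mathbb K_W)$.

*The terms with $y\ne1$.* These form a subcomplex. Filter it by the smallest face $\Pi$ containing the support of $y$. The graded piece for $\Pi$ is
$$I_\Pi\otimes\Lambda[t_u:\ell_u|_\Pi=0]\otimes\wedge^\bullet\widetilde M,\qquad I_\Pi=\ker\big(\mathrm{SR}(\mathcal T|_\Pi)\to\mathrm{SR}(\mathcal T|_{\partial\Pi})\big).$$
The module $I_\Pi$ is Cohen–Macaulay of dimension $\dim\Pi+1$, because $\Pi$ is a ball and $\partial\Pi$ is a sphere.

Split $\widetilde M=\Pi^\perp\oplus\widetilde M/\Pi^\perp$. The graded piece becomes a tensor product of two Koszul complexes of regular sequences. One has differential $\sum y_x\iota_x$, with cohomology in exterior degree $0$. The other has differential $\sum b_ut_u\,\ell_u\wedge$, with cohomology in $t$-degree $0$ and exterior degree $\operatorname{codim}\Pi$. So the cohomology lies in level $n-\operatorname{codim}\Pi\le n$.

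*The terms with $y=1$.* The quotient complex is the Koszul complex of the ring $\mathrm{SR}(V)[w]$ on the $n+2$ elements
$$w+\sum a_ub_ut_u,\qquad\sum\langle u,\xi\rangle b_ut_u\quad(\xi\text{ in a basis of }N).\tag{1}$$
By the standard presentation of the cohomology of a toric variety, these form a regular sequence with quotient $H^*(V;\Lambda)$. Here $b_ut_u\mapsto[D_u]$ and $w\mapsto-c_1(\mathcal L)$. The cohomology lies in exterior degree $n+2$, so $H^{2j}(V)$ has level $2j-2$.

Combining the two parts gives
$$H^f(G)\cong H^{f+2}(V;\Lambda)\qquad\text{for }f>n .$$
This vanishes for $f>2n$. A function $g$ of order $f/2$ maps to $-c_1(\mathcal L)\cdot[g]$. By hard Lefschetz, $c_1(\mathcal L):H^f(V)\to H^{f+2}(V)$ is onto for $f\ge n$. Since $2\kappa\ge n$, the result follows from the last paragraph of §3.1. ∎

**Lemma 5.** *The set $\operatorname{Crit}(W)\cap Z$ is open and closed in $\operatorname{Crit}(W)$. The category $\mathrm{MF}_Z(Y_\Lambda,W)$ is smooth and proper, and it is the split-closed derived category of $(B\otimes\Lambda,\mu^B(b))$.*

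*Proof.* The logarithmic derivatives of $W$ vanish on $\operatorname{Crit}(W)$. Their leading forms are the elements (1), which generate an ideal of finite codimension. So the fixed point of $\operatorname{Spec}\mathcal O(Y)$ is an isolated common zero. Its preimage is $Z$, which proves the first claim.

Let $U\subset Y_\Lambda$ be the complement of the other critical components. Then $\mathrm{MF}_Z(Y_\Lambda,W)=\mathrm{MF}(U,W)$. A potential on a smooth variety with proper critical locus has a smooth and proper factorization category [Pr].

Variation of GIT identifies this category with the factorizations on $\mathcal Y$ supported on $\mathcal S$. These are split-generated by coherent sheaves on $\mathcal S$ [Or, BFK1], hence by the $\mathcal K_j$. ∎

## 4. Spheres mirror to line bundles

Take $X$ transverse to the toric strata, with equation $f=0$ on the torus. Grade $X^\circ$ using the residue $\Omega$ of $d\log z/f$.

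Put $\mathbb T=M_{\mathbb R}/M$, so that $T^*\mathbb T=\mathbb T\times N_{\mathbb R}$. Let $e$ run over the nonzero vertices of $\mathcal T_0$. Let $\mathbb L\subset S^*\mathbb T$ consist of the $(\theta,\xi)$ such that $\langle\theta,e\rangle\in\mathbb Z$ for every generator $e$ of the smallest cone containing $\xi$.

We use the following results. We suppress conventional reflections and passages to opposite categories.

**(a)** [GS, Zh]; see also [GHHPS, §2]. The manifold $X^\circ$ is Liouville deformation equivalent to a tailored hypersurface $F$. Near its skeleton, $F$ is given by
$$\tilde f=\sum_e\rho_e(\mathrm{Log}|z|)\,z^e=1,\qquad\rho_e\ge0.$$
The ambient Kähler potential is a convex function of $\mathrm{Log}|z|$, homogeneous of degree two. So the ambient Liouville field $\zeta$ is radial in $\mathrm{Log}|z|$.

Along the skeleton, $\zeta$ is not tangent to $F$, and each nonzero term of $\tilde f$ is real, positive, and satisfies $|z^e|>1$. Projection along $\zeta$ embeds a neighbourhood of the skeleton in $S^*\mathbb T$, as a Liouville hypersurface with core $\mathbb L$.

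**(b)** [GS]. There are equivalences of split-closed categories
$$\mathcal W(F)\simeq\mathrm{Coh}(\partial\mathcal S),\qquad\mathcal W(T^*\mathbb T,\mathbb L)\simeq\mathrm{Coh}(\mathcal S).$$
They identify the cup functor with $i_*$.

**(c)** [GPS]. The outward conormal of a small ball about $\theta$ corepresents the stalk at $\theta$, on sheaves with microsupport in $\mathbb L$. Its mirror is a line bundle, up to shift [Bon, FH]. Stalks detect zero objects, so finitely many of these conormals split-generate.

**(d)** [GHHPS, §3.3 and Appendix A]. Suppose the boundary of a Lagrangian is the negative push-off of the Legendrian lift of a compact exact Lagrangian $L\subset F$. Then the right adjoint of the cup functor sends it to $L$.

**Proposition 6.** *There are graded Lagrangian spheres $L_1,\dots,L_k\subset X^\circ$ that correspond under (b) to $i^*E_1,\dots,i^*E_k$, where the $E_j$ are line bundles split-generating $\mathrm{Coh}(\mathcal S)$.*

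The proof uses Lagrangian sections in the manner of Abouzaid [Ab1].

*Proof. Step 1: an invariant collar.* Let $J_0$ be the complex structure. By (a), along the skeleton $d\tilde f(\zeta)$ is real and nonzero, while
$$d\tilde f(J_0\zeta)=\sqrt{-1}\sum_e\rho_e\,|z^e|\log|z^e|$$
is imaginary and nonzero.

The field $J_0\zeta$ is the Hamiltonian field of the potential. So it projects to a multiple of the Reeb field of a $\mathbb T$-invariant contact form on $S^*\mathbb T$. That Reeb flow is
$$(\theta,\xi)\mapsto(\theta+t\,dg(\xi),\xi),$$
for a positive function $g$ that is homogeneous of degree one.

By the computation above, this flow is transverse to the image of $F$ along $\mathbb L$. After shrinking $F$ towards its core, it is therefore a Liouville hypersurface for the invariant contact form, with the same completion. We obtain a Reeb collar $F\times(-\delta,\delta)$ whose projection to $F$ preserves the direction of $\xi$.

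*Step 2: spheres.* For a smooth function $h$ on $N_{\mathbb R}$, homogeneous of degree one at infinity, let $\Delta_h=\{(dh(\xi),\xi)\}$. The conormal in (c) is $\Delta_{h_0}$, where $h_0=\langle\theta,\xi\rangle+\epsilon|\xi|$ at infinity. Put $m_e=\lfloor\langle\theta,e\rangle\rfloor+1$.

Given real numbers $s=(s_e)$, take the piecewise linear function with values $s_e$. Let $h[s]$ be its mollification at scale $\eta|\xi|$. Write a unit vector as $\xi=\sum\xi_ee$ in its smallest cone. Then, for a fixed constant $C$,
$$\langle dh[s](\xi),e\rangle=s_e+O(\eta)\qquad\text{whenever }\xi_e\ge C\eta.\tag{2}$$

Hence the Legendrian boundary of $\Delta_{h[m]}$ is $O(\eta)$-close to $\mathbb L$. For small $\eta$ it lies in $F\times(-\delta/3,\delta/3)$. It is a section over the sphere of directions. So it projects to an *embedded* exact Lagrangian sphere $L\subset F$.

*Step 3: an isotopy.* Interpolate linearly from $h_0$ to $h[m-\frac12]$, and then to $h_1=h[m]-\frac\delta2g$. We claim that the Legendrian boundary never meets $\mathbb L$, provided that $\epsilon$ and $\delta$ are small and $\eta\ll\delta$.

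Fix a unit vector $\xi$. Euler's identity gives $\sum\xi_e\langle d|\xi|,e\rangle=1$. So for some $e$, both $\xi_e$ and $\langle d|\xi|,e\rangle$ exceed a fixed positive constant. By (2), for this $e$ we have $\langle dh(\xi),e\rangle\in(m_e-1,m_e)$ at both ends of the first interpolation, and hence throughout it. The second interpolation is handled in the same way, with $g$ in place of $|\xi|$.

Thus $\Delta_{h_0}\cong\Delta_{h_1}$. By (b), (c) and (d), the sphere $L$ corresponds to $i^!$ of a shifted line bundle. Finally, $i^!=i^*(\,\cdot\otimes K_{\mathcal S}^{-1})[-1]$. Take finitely many $\theta$ as in (c), adjust the gradings, and move the spheres into $X^\circ$ by the Liouville flow. ∎

## 5. The A-side

By Moser's theorem, we may choose $X\in|\mathcal L|$ freely. We may also take $\omega$ invariant under the compact torus and anti-invariant under complex conjugation.

### 5.1 Ovals

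Let $f_0$ be the sum of the monomials that lie on an edge of $P$ at distance $2$ from one of its endpoints. Edges have length at least $4$. So, in the chart $(x_0,\dots,x_n)$ at any fixed point,
$$f_0=\sum x_j^2+O(|x|^3).$$
Subtract from $f_0$ a small positive multiple of the sum of the vertex monomials. Then make a much smaller generic real perturbation.

The resulting $X$ is transverse to the toric strata. Near each fixed point, its real locus contains a small convex Lagrangian sphere $S$. After rescaling, $S$ is as close as we like to the unit sphere, and the metric is as close as we like to a constant diagonal metric.

Given $u$, choose a chart in which $D_u=\{x_0=0\}$. On $S$ put
$$h_\pm=\pm x_0+x_1+\dots+x_n .$$
Let $S_\pm=S_\pm(u)$ be the graphs of $\epsilon\,dh_\pm$ in a Weinstein neighbourhood of $S$. On these graphs the complex coordinate $x_j$ equals
$$x_j+\sqrt{-1}\,\epsilon\langle\nabla x_j,\nabla h_\pm\rangle+O(\epsilon^2),$$
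with gradients taken on $S$. Along $S\cap\{x_j=0\}$, this inner product has the sign of the coefficient of $x_j$ in $h_\pm$.

So, for small $\epsilon$, each set $x_j(S_\pm)$ misses a closed imaginary half-axis. In particular $S_\pm\subset X^\circ$. For $j>0$ the two spheres miss the same half-axis, and for $j=0$ they miss opposite ones.

The spheres $S_+$ and $S_-$ meet transversely in two points $p_0,p_1$, lying over the extrema of $x_0$. We conclude:

> $(*)$ A loop going from $p_0$ to $p_1$ in $S_+$ and back in $S_-$ links $D_u$ once, up to sign, and links no other toric divisor.

### 5.2 The Fukaya category

Call an almost complex structure $J$ *adapted* if it is $\omega$-tame, close to $J_0$, and preserves each $X\cap D_u$.

**Lemma 7.** *For generic adapted $J$, there are no nonconstant $J$-holomorphic spheres. There are also no nonconstant $J$-holomorphic discs on any $L_j$ or $S_\pm(u)$.*

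*Proof.* Consider a simple sphere of class $\beta$. Let $X'=X\cap V'$ be the smallest stratum containing it, and let $m=\dim X'$. We can perturb $J$ freely along the open part of $X'$, so for generic $J$ the sphere is regular in $X'$.

The class $\beta$ meets all toric divisors of $V'$ nonnegatively. It has positive area, so it meets at least one of them positively.

Suppose $m\ge3$. Write $K_{V'}+\mathcal L$ as a toric divisor using a vertex of its polytope that is not on the corresponding facet. Then (H2) and Lemma 1 give $K_{X'}\cdot\beta\ge m-2$. For $m=2$ the same bound holds, because $K_{V'}+\mathcal L$ is nef. In both cases the moduli space has dimension
$$2(m-3)-2K_{X'}\cdot\beta<0.$$
For $m=1$, the polygon of $V'$ has an interior lattice point by (H1), so $X'$ has positive genus. Hence there are no spheres.

If a nonconstant disc exists, then so does a simple one [La]. Cap it off inside the Lagrangian sphere. The same use of Lemma 1 shows that its Maslov index is at most $-2\kappa$. Its moduli space has dimension at most $n-3-2\kappa<0$. ∎

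Fix such a $J$. The objects of $\mathcal F(X,\omega)$ are all closed, embedded, oriented, spin Lagrangians that bound no nonconstant $J$-holomorphic disc. We define the operations as in [Se2], using this fixed $J$ and Hamiltonian perturbations. No bubbling occurs, so the classical constructions of the category and of its open–closed map apply.

For tuples of our spheres, choose perturbations supported away from the divisors. Weight each polygon by $r^\alpha=\prod r_u^{\alpha_u}$, where $\alpha_u\ge0$ is its intersection number with $D_u$.

The terms with $\alpha=0$ define the exact Fukaya category of $X^\circ$. Indeed, every sphere has $\sum\lambda_uD_u\cdot\beta>0$. So no sphere bubbles off from these polygons when $J$ is deformed to $J_0$ through adapted structures.

Substituting $r_u=q^{\lambda_u}$, and rescaling generators by their actions, recovers the corresponding full subcategory of $\mathcal F(X,\omega)$.

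Lifting the spheres to the $M$-cover of $X^\circ$ assigns weights to the generators. Endomorphisms of a sphere have weight zero. The form $\Omega$ vanishes to order $a_u-1$ along $D_u$. By the index formula, the coefficient $\mu^A_\alpha$ of $r^\alpha$ has bidegree
$$\Big(\sum\alpha_uu,\ \ 2+2\sum\alpha_u(a_u-1)\Big).\tag{3}$$
Thus $r_u$ has the same bidegree as $b_u$. Each operation is polynomial in $r$, and Lemma 2 applies.

The level of (3) is
$$2+2\min_{P^\circ}\sum\alpha_u(\ell_u-1).$$
The minimum is attained at a vertex, so Lemma 1 gives
$$\operatorname{lev}\mu_\alpha^A=2\ \text{ for conical }\alpha,\qquad\operatorname{lev}\mu_\alpha^A\ge2+2\kappa\ \text{ otherwise.}\tag{4}$$

### 5.3 The first-order classes

Write $\mu^A_u$ for the coefficient of $r_u$.

**Proposition 8.** *The class of $\mu^A_u$ is nonzero in the Hochschild cohomology of $\{L_1,\dots,L_k\}\subset\mathcal F(X^\circ)$.*

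*Proof.* Under (b), the spheres $S_\pm$ become complexes with finite-dimensional total Ext to every coherent sheaf. They are therefore perfect, and so they are split-generated by the $L_j$. By Morita invariance, it suffices to show that $\mu_u^A$ is not a coboundary on the subcategory $\{S_+,S_-\}$.

Use small Floer data and perfect Morse functions. Then $\hom(S_+,S_-)$ has basis $p_0,p_1$, and $\hom(S_-,S_+)$ has the dual basis $p_0^\vee,p_1^\vee$. Their bidegrees satisfy $|p_i|+|p_i^\vee|=(0,n)$.

In $T^*S$ the two graphs are isomorphic. With suitable labelling, we have $\mu^2(p_1^\vee,p_0)=\pm1_{S_+}$ there. The contributing polygons have energy $O(\epsilon)$. By the monotonicity lemma, polygons of such energy stay in the Weinstein neighbourhood, both in $T^*S$ and in $X$. This holds uniformly for $J$ near $J_0$.

By $(*)$ and positivity of intersections, these polygons have weight $r_u$. Conversely, every polygon in $X$ with these corners and weight $r_u$ has the same energy. Therefore
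$$\mu^A_u(p_1^\vee,p_0)=\pm1_{S_+}.$$

Put $\nu=(u,2a_u-2)$. By (3), $|p_0|+|p_1^\vee|+\nu=0$. Hence
$$|p_1|=|p_0|+\nu+(0,n),\qquad|p_0^\vee|=|p_1^\vee|+\nu+(0,n).$$

Suppose that $\mu_u^A=[\mu_0^A,\gamma]$. We may take $\gamma$ homogeneous of weight $u$. Then:

- The length-zero part of $\gamma$ vanishes, for weight reasons.
- The length-one part shifts bidegrees by $\nu$, so it kills $p_0$ and $p_1^\vee$.
- The differential $(\mu_0^A)^1$ and the product $\mu_0^A(p_1^\vee,p_0)$ vanish, for bidegree reasons.

So $[\mu_0^A,\gamma](p_1^\vee,p_0)=0$, a contradiction. ∎

## 6. Proof of Theorem A

By Proposition 6 and Lemma 2, we can regard $\mu^A(r)$ as a deformation of the $\mathbb Z$-graded category $B$. The endomorphisms of each object of $B$ are $H^*(S^n)$, in weight zero.

### Step 1: the two weight gradings agree

Let $\mathcal G$ be the group of $\mathbb Z$-graded $A_\infty$-automorphisms of $B$ that fix the objects. It is an extension of an algebraic subgroup of $GL(B)$ by a pro-unipotent group. So its maximal tori are conjugate, and they inject into $GL(B)$.

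The two weight gradings give tori $\mathbf T_A$ and $\mathbf T_B$ mapping to $\mathcal G$. Rescaling the objects gives a third torus $\mathbf T_0$, which acts trivially on Hochschild cochains.

An element of $\operatorname{Lie}\mathcal G$ is a Hochschild cocycle of degree one. By Proposition 3(3), it lies in $\operatorname{Lie}\mathbf T_B$ modulo coboundaries. The linear part of such a coboundary is a commutator with degree-zero endomorphisms of the objects, so it lies in $\operatorname{Lie}\mathbf T_0$. Hence $\mathbf T_B\mathbf T_0$ is a maximal torus.

After conjugation, $\mathbf T_A$ maps into $\mathbf T_B\mathbf T_0$. The torus $\mathbf T_B$ acts faithfully on cochains, because the $u$ generate $M$ and each $t_u$ is nonzero. So there is a homomorphism $\Gamma:M\to M$ such that a cochain of B-weight $v$ has A-weight $\Gamma v$.

By Propositions 8 and 3(1), each $u$ equals $\Gamma v_u$ for some $v_u$ with $\varphi(v_u)\le a_u$. So $\Gamma$ is surjective, and hence lies in $GL(M)$. Its inverse maps the polytope
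$$\operatorname{conv}(u/a_u)=\{\varphi\le1\}$$
into itself. It preserves volume, so it maps this polytope onto itself.

Thus $\Gamma$ is dual to a lattice symmetry of $P$ fixing $0$. Transporting $\mathcal T_0$ and the $E_j$ by this symmetry, we may assume $\Gamma=\mathrm{id}$.

### Step 2: the conical terms

Let $\mu^B_\alpha$ be the coefficient of $\prod b_u^{\alpha_u}$ in $\mu^B$. By Propositions 3(2) and 8, there are $c_u\in\mathbb C^*$ with $[\mu^A_u]=c_u[\mu^B_u]$.

We arrange that $\mu^A_\alpha=c^\alpha\mu^B_\alpha$ for all conical $\alpha$, by induction on $|\alpha|$.

Every multi-index below a conical one is conical. So the $A_\infty$-equations and the induction hypothesis show that $\mu^A_\alpha-c^\alpha\mu^B_\alpha$ is a cocycle for $\mu_0$. For $|\alpha|=1$ it is exact by the choice of $c_u$. For $|\alpha|\ge2$, put $v=\sum\alpha_uu$. The cocycle has degree
$$2+2\psi(v)=2\varphi(v)+2-2|\alpha|<2\varphi(v),$$
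so it is exact by Proposition 3(1).

Remove it by a homogeneous gauge transformation $\exp(r^\alpha\gamma_\alpha)$. Since $v\ne0$, the cochain $\gamma_\alpha$ has no length-zero part.

The composite of these transformations converges $r$-adically. By homogeneity, it and its inverse are polynomial in $r$ in each length. So we may specialize.

Set $r_u=q^{\lambda_u}$ and $b_u=c_uq^{\lambda_u}$, and set the other $b_\ell$ to zero. The estimate (4) also applies to $\mu^B_\alpha$. Hence $\mu^A-\mu^B(b)$ has level at least $2+2\kappa$.

### Step 3: the remaining terms

Suppose that $x=\mu^A-\mu^B(b)$ has level at least $f$, where $f\ge2+2\kappa\ge4$ is even. We have
$$2[\mu^B(b),x]+[x,x]=0.$$
The term $[x,x]$ has level at least $2f-1>f+1$. So the level $f$ part $x_f$ satisfies $d_0x_f=0$. By Proposition 4,
$$x_f=d_0\gamma+\sum_{\operatorname{ord}\ell=f/2}\beta_\ell\Big(\frac{\partial\mu^B}{\partial b_\ell}\Big)_f,\qquad\gamma\in G^{f-1},$$
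where the sum is absent if $f>2n$.

A length-zero part of $\gamma$ would have weight zero and degree $f-1\ge2\kappa+1>n$. So it vanishes.

Replace $b_\ell$ by $b_\ell+\beta_\ell$. Change $\mu^A$ by the gauge transformation $\exp(\pm\gamma)$ that subtracts $d_0\gamma$. The nonlinear effects of both changes have level at least $2f-2>f$, and $d_0$ is unchanged. The new difference therefore has level at least $f+2$.

Now iterate. The coefficients $b_\ell$ stop changing once $f>2n$. The gauge transformations converge, because each length involves only finitely many levels. We obtain an isomorphism of $\mathbb Z/2$-graded $A_\infty$-categories
$$(B\otimes\Lambda,\mu^A)\cong(B\otimes\Lambda,\mu^B(b)).$$

Let $\mathcal A\subset\mathcal F(X,\omega)$ be the full subcategory on the $L_j$. By Lemma 5,
$$D^\pi\mathcal A\simeq\mathrm{MF}_Z(Y_\Lambda,W),$$
and $\mathcal A$ is smooth and proper.

### Step 4: generation

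We use the automatic generation argument of Ganatra [Ga] and Sanda [Sa].

The open–closed map $HH_*(\mathcal A)\to H^*(X;\Lambda)$ is linear over quantum cohomology. Here the quantum product is the cup product, since there are no holomorphic spheres. The map also carries the Mukai pairing to the Poincaré pairing, up to sign. For tautologically unobstructed Lagrangians this is proved in the appendix of [Ga].

The group $HH_*(\mathcal A)$ is nonzero, because its dual is $HH^*(\mathcal A)$ by the weak Calabi–Yau structure. The Mukai pairing on it is nondegenerate, because $\mathcal A$ is smooth and proper (Shklyarov's theorem; see [Ga]).

So the image of the open–closed map is a nonzero ideal on which the Poincaré pairing is nondegenerate. Every nonzero ideal contains the point class. By nondegeneracy, the image then contains an element with nonzero component in $H^0$. Such an element is invertible, so the image contains $1$.

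By Abouzaid's criterion [Ab2], $\mathcal A$ split-generates $\mathcal F(X,\omega)$. This proves Theorem A. ∎

## 7. Gluing from pairs of pants

The maximal simplices of $\mathcal T$ index the pieces of Mikhalkin's pants decomposition of $X^\circ$. For $\sigma\in\mathcal T$, let $U_\sigma\subset Y_\Lambda$ be the toric chart. With $U$ as in Lemma 5, put
$$\mathcal B(\sigma)=\operatorname{Ind}\mathrm{MF}(U\cap U_\sigma,W).$$

**Corollary B.** *Under (H1)–(H3),*
$$\operatorname{Ind}D^\pi\mathcal F(X,\omega)\simeq\varprojlim_{\sigma\in\mathcal T}\mathcal B(\sigma).$$
*If $\sigma$ is a $j$-simplex in the interior of $P^\circ$, then*
$$\mathcal B(\sigma)\simeq\operatorname{Ind}\mathrm{MF}(\mathbb A^{j+1}\times\mathbb G_m^{\,n+1-j},\,x_0\cdots x_j).$$

For $j\ge1$, the last category is the Ind-completed $\mathbb Z/2$-graded wrapped Fukaya category of the product of a $(j-1)$-dimensional pair of pants with $(\mathbb C^*)^{n+1-j}$ [Na, GS]. So the compactification changes the local categories only in a boundary layer of $P$. This is a compact, higher-dimensional counterpart of the gluing theorem of [PS1].

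*Proof.* The first statement follows from Theorem A and Zariski descent for Ind-completed matrix factorizations [Pr, Proposition A.3.1]. The open torus contributes zero, because $W$ has no critical point on its intersection with $U$.

If $\sigma$ lies in the interior of $P^\circ$, every monomial of $W$ other than $w$ has $\ell\ge2$ at the vertices of $\sigma$. So on $U_\sigma$ we have
$$W=w(1+wh),\qquad w=x_0\cdots x_j,$$
with $h$ regular. The substitution $x_0\mapsto x_0(1+wh)$ is an automorphism of the formal neighbourhood of $\{w=0\}$, and it carries $w$ to $W$. The split-closed factorization category depends only on the formal neighbourhood of the singular locus [Or, Pr]. ∎

## References

- [Ab1] M. Abouzaid, *Homogeneous coordinate rings and mirror symmetry for toric varieties*, Geom. Topol. 10 (2006).
- [Ab2] M. Abouzaid, *A geometric criterion for generating the Fukaya category*, Publ. Math. IHÉS 112 (2010).
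- [BFK1] M. Ballard, D. Favero, L. Katzarkov, *A category of kernels for equivariant factorizations and its implications for Hodge theory*, arXiv:1105.3177.
- [BFK2] M. Ballard, D. Favero, L. Katzarkov, *Variation of geometric invariant theory quotients and derived categories*, J. reine angew. Math. 746 (2019).
- [Bon] A. Bondal, *Derived categories of toric varieties*, Oberwolfach Rep. 3 (2006).
- [Bor] L. Borisov, *On stringy cohomology spaces*, Duke Math. J. 163 (2014).
- [Ef] A. Efimov, *Homological mirror symmetry for curves of higher genus*, arXiv:0907.3903.
- [FH] D. Favero, J. Huang, *Homotopy path algebras*.
- [Ga] S. Ganatra, *Automatically generating Fukaya categories and computing quantum cohomology*, arXiv:1605.07702.
- [GHHPS] S. Ganatra, A. Hanlon, J. Hicks, D. Pomerleano, N. Sheridan, *Homological mirror symmetry for Batyrev mirror pairs*, arXiv:2406.05272.
- [GKR] M. Gross, L. Katzarkov, H. Ruddat, *Towards mirror symmetry for varieties of general type*, Adv. Math. 308 (2017).
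- [GPS] S. Ganatra, J. Pardon, V. Shende, *Microlocal Morse theory of wrapped Fukaya categories*, Ann. of Math. 199 (2024).
- [GS] B. Gammage, V. Shende, *Mirror symmetry for very affine hypersurfaces*, Acta Math. 229 (2022).
- [Is] M. U. Isik, *Equivalence of the derived category of a variety with a singularity category*, IMRN (2013).
- [La] L. Lazzarini, *Existence of a somewhere injective pseudo-holomorphic disc*, GAFA 10 (2000).
- [LP] K. Lin, D. Pomerleano, *Global matrix factorizations*, Math. Res. Lett. 20 (2013).
- [Na] D. Nadler, *Wrapped microlocal sheaves on pairs of pants*, arXiv:1604.00114.
- [Or] D. Orlov, *Formal completions and idempotent completions of triangulated categories of singularities*, Adv. Math. 226 (2011).
- [Pr] A. Preygel, *Thom–Sebastiani and duality for matrix factorizations*, arXiv:1101.5834.
- [PS1] J. Pascaleff, N. Sibilla, *Topological Fukaya category and mirror symmetry for punctured surfaces*, arXiv:1604.06448.
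- [PS2] J. Pascaleff, N. Sibilla, *Fukaya categories of higher-genus surfaces and pants decompositions*, arXiv:2103.03366.
- [Sa] F. Sanda, *Computation of quantum cohomology from Fukaya categories*, IMRN (2021).
- [Se1] P. Seidel, *Homological mirror symmetry for the genus two curve*, arXiv:0812.1171.
- [Se2] P. Seidel, *Fukaya categories and Picard–Lefschetz theory*, EMS (2008).
- [Sh1] N. Sheridan, *Homological mirror symmetry for Calabi–Yau hypersurfaces in projective space*, arXiv:1111.0632.
- [Sh2] N. Sheridan, *On the Fukaya category of a Fano hypersurface in projective space*, arXiv:1306.4143.
- [U] K. Ueda, *On the Fukaya categories of projective hypersurfaces of general type*, arXiv:2505.00910.
- [Zh] P. Zhou, *Lagrangian skeleta of hypersurfaces in $(\mathbb C^*)^n$*, Selecta Math. 26 (2020).
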